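\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,caption}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Persistence of the Fermi--Pasta--Ulam packet\\ in the thermodynamic limit}
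\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the Fermi--Pasta--Ulam chain a long-wave packet of amplitude
$\eps^{1/2}$ keeps its energy at wave numbers of order $\eps^{1/4}$ up to time
$\eps^{-5/4+\delta}$, uniformly in the number of particles. Earlier results for
periodic chains required a spatial period of order $\eps^{-1/4}$ and reached
time $\eps^{-1}$. For the Toda chain we obtain localization for all time.
The proof sums the Toda Hamiltonians into an analytic energy, adapting a
construction of Wang and Zeng for KdV, and uses a coercivity estimate that does
not depend on the length of the chain.
\end{abstract}

\section{Introduction}

We study the periodic Fermi--Pasta--Ulam (FPU) chain
\begin{equation}\label{fpu}
 \dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\Z/N\Z,
\end{equation}
where $V(r)=\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4+\cdots$ is real analytic
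near $0$ and $\alpha\ne0$. Fermi, Pasta and Ulam \cite{FPU} put energy into the
longest wave and saw it remain in a few low modes instead of spreading over all
of them. The accepted explanation is that a packet of low modes forms quickly
and is then metastable \cite{Fu}, because \eqref{fpu} is close to the integrable
Toda chain \cite{FFM,BCP}, whose potential is
$V_T(r)=(e^{2\alpha r}-1-2\alpha r)/(4\alpha^2)$. We fix an integer $\nu\geq3$
with
\[
 V(r)-V_T(r)=O(r^{\nu+1}).
\]
One can always take $\nu=3$, and one can take $\nu=4$ if $\beta=\frac23\alpha^2$.

We first fix the notation. For an $N$-periodic sequence let
$\av f=N^{-1}\sum_{n=1}^Nf_n$, $\norm f_q=\av{|f|^q}^{1/q}$ and
$\wh f(\xi)=\av{fe^{-i\xi n}}$, where $\xi\in\frac{2\pi}N\Z\cap(-\pi,\pi]$.
The frequency of the mode $\xi$ and its energy per particle are
\[
 \omega(\xi)=2|\sin(\xi/2)|,\qquad
 E_\xi=\tfrac12\bigl(|\wh r(\xi)|^2+|\wh p(\xi)|^2\bigr).
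\]
For $M\geq1$ and $\mu>0$, let $\cP(\mu,M)$ be the set of data
\[
 (r_n,p_n)=\mu^2F(\mu n),
\]
where $F:\R\to\R^2$ has period $\mu N$ and extends holomorphically to
$|\operatorname{Im}x|<1/M$ with $|F|\leq M$. For an absolute $M$, this class
contains every superposition of modes $|\xi|\leq\mu$ of amplitude at most
$\mu^2$. The energy per particle is at most of order $\eps=\mu^4$.

Heuristics and simulations indicate that the packet has width $\eps^{1/4}$ and
forms in a time $\eps^{-3/4}$ \cite{Sh,BGG}. Its observed lifetime in long
chains is about $\eps^{-9/4}$ \cite{BeP}. For statistical mechanics the relevant
regime is the thermodynamic limit, and the basic question (see the survey
\cite{BCMM}) is:
\begin{equation}\label{question}
 \text{Does the packet outlive its formation time when $N\to\infty$ with $\eps$ fixed?}
\end{equation}

The rigorous results are of two kinds. Those of the first kind treat packets of
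spatial period $O(1/\mu)$. Bambusi and Ponno \cite{BP} used the KdV
approximation (see also \cite{SW}) to obtain localization up to the formation
time $\mu^{-3}$. Bambusi and Maspero \cite{BM} constructed Birkhoff coordinates
for Toda on a small ball of radius $O(N^{-2})$. For $N=1/\mu$ they deduced
exponential localization for all time in the Toda chain, and up to time
$\mu^{-4}$ in the FPU chain. They also proved that their coordinates do not
extend analytically, with uniform bounds, to balls of radius $N^{-s}$ with
$s<2$. Results of the second kind are uniform in $N$. Maiocchi, Bambusi and
Carati \cite{MBC} and Grava, Maspero, Mazzuca and Ponno \cite{GMMP} constructed
adiabatic invariants for data that are typical for the Gibbs measure. Such data
already have their energy spread over all modes.

\begin{center}\small
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Work}&\textbf{Data}&\textbf{Spatial period}&\textbf{Time for $\nu=3$}\\
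\midrule
Bambusi--Ponno \cite{BP}&packet&$O(\eps^{-1/4})$&$\eps^{-3/4}$\\
Bambusi--Maspero \cite{BM}&small packet&$O(\eps^{-1/4})$&$\eps^{-1}$\\
Gibbs averaging \cite{MBC,GMMP}&equilibrium&arbitrary&$\eps^{-1+\delta}$\\
Theorem \ref{thm-fpu}&packet&arbitrary&$\eps^{-5/4+\delta}$\\
\bottomrule
\end{tabular}
\captionsetup{hypcap=false,font=small}
\captionof{table}{Stability times for the periodic FPU chain.}
\end{center}

To our knowledge, \eqref{question} has remained open, even for the Toda chain.
We answer it for all data in $\cP(\mu,M)$.

\begin{theorem}\label{thm-fpu}
Let $M\geq1$, $0<\delta<1$, and let $m\geq1$ be an integer. There are
$\mu_0,C>0$, depending only on $V,\nu,M,\delta,m$, with the following property.
For every $N$, every $0<\mu<\mu_0$ and every datum in $\cP(\mu,M)$, the solution
of \eqref{fpu} exists for
\[
 |t|\leq T:=\mu^{-(2\nu-1)+\delta}
\]
and satisfies there
\begin{align}
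 \sum_\xi\bigl(1+\omega(\xi)/\mu\bigr)^{2m}E_\xi(t)&\leq C\mu^4,\label{main-sob}\\
 \sum_\xi\exp\bigl(\omega(\xi)/\mu^{1-\delta}\bigr)E_\xi(t)&\leq C\mu^4.\label{main-exp}
\end{align}
\end{theorem}

\begin{theorem}\label{thm-toda}
Let $V=V_T$, let $M,\delta,m$ be as above, and let $K\geq1$. There are
$\mu_0,C>0$ such that for every $N$, every $0<\mu<\mu_0$ and every datum in
$\cP(\mu,M)$,
\begin{equation}\label{main-toda}
 \sup_{t\in\R}\sum_\xi\bigl(1+\omega(\xi)/\mu\bigr)^{2m}
 \Bigl(|\wh{V'(r)}(\xi)|^2+|\wh p(\xi)|^2\Bigr)\leq C\mu^4.
\end{equation}
If $N\leq\mu^{-K}$, then \eqref{main-sob} and \eqref{main-exp} also hold for all
$t\in\R$.
\end{theorem}

\begin{remark}
Estimate \eqref{main-sob} gives the predicted width $\eps^{1/4}$ without loss.
The exponential estimate \eqref{main-exp} loses a factor $\mu^{-\delta}$ in the
width, which \cite{BM} does not lose in its range of data and times. We do not
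claim that $T$ is optimal: the simulations in \cite{BeP} and the formal normal
forms in \cite{GPR} suggest longer times.

The hypothesis on the data is pointwise. A packet with independent random phases
has amplitude $O((\eps\log N)^{1/2})$ with high probability, so the theorems
apply to it with $\mu=(\eps\log N)^{1/4}$. This costs only a small power of
$\eps$ when $\log N\leq\eps^{-\delta}$, but it does not cover arbitrarily long
chains with random phases.
\end{remark}

Our starting point is the recent proof by Wang and Zeng \cite{WZ} that analytic
solutions of KdV on the line keep a fixed strip of analyticity. They expand the
Riccati equation in products of resolvents and observe that every pole is
bounded by \emph{half} the sum of the interacting frequencies. This bounds the
multipliers of all the Hamiltonians at once, and lets them sum the hierarchy
with the Taylor coefficients of $\cosh$. We carry this idea to the lattice,
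where a contour integral around the poles takes the place of their positive
measure. With $u=(V_T'(r),p)$ and $Df_n=f_{n+1}-f_n$, we obtain Toda
Hamiltonians $\cH_m=\frac12\norm{D^mu}_2^2+O(u^3)$ and the energy
\[
 \cE_\sigma=\sum_{m}\frac{(2\sigma)^{2m}}{(2m)!}\cH_m .
\]

The argument of \cite{WZ} needs the total $L^2$ norm to be small at scale
$\sigma$. This fails in the thermodynamic limit, where energy collected from a
long stretch of the chain could concentrate at one place. We exclude this by
proving
\[
 \norm{D^mu}_2^2+\norm u_{m+2}^{m+2}\leq C\cH_m+C'\mu^{2m+4}
\]
with constants independent of $N$. We then bound the multipliers at complex
frequencies, so that all factors but two can be measured in a supremum norm.
Finally we omit the first terms of $\cE_\sigma$, so that it sees only the tail
of the packet.

Section \ref{sec-contour} gives the multiplier bounds and Section
\ref{sec-coercive} the coercivity estimate. The analytic energy is constructed
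in Section \ref{sec-energy}, and the theorems are proved in Section
\ref{sec-proof}. Constants $C,c>0$ never depend on $N$, $\mu$, $\sigma$, $t$ or
the degree $k$, and $\mu$ is always small in terms of the fixed parameters.

\section{Contour representation}\label{sec-contour}

\subsection{The Toda Hamiltonians}

Multiplying $(r,p)$ by $2\alpha$, we may assume $V_T(r)=e^r-1-r$. Put
\[
 a=e^{r/2},\qquad v=e^r-1,\qquad u=(v,p),\qquad
 \cR(v)=V'(\log(1+v))-v=O(v^\nu).
\]
Write $(f_-)_n=f_{n-1}$. Then \eqref{fpu} is the Toda equation for $u$ with the
additional term
\[
 P(u)=\bigl(0,\ \cR(v)-\cR(v_-)\bigr).
\]
On $\ell^2(\Z)$ consider the periodic operators
\[
 (L\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+p_n\psi_n,\qquad
 (B\psi)_n=\tfrac12(a_n\psi_{n+1}-a_{n-1}\psi_{n-1}).
\]
Flaschka's computation \cite{Fl} gives $\dot L=[B,L]+\cR(v)-\cR(v_-)$. As $B$ is
skew-adjoint,
\begin{equation}\label{normL}
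 \norm{L(t)}\leq\norm{L(0)}+\int_0^t\norm{P(u)}_\infty\dd t',\qquad t\geq0.
\end{equation}

Let $\tau A=\av{A_{nn}}$ be the trace per site. We use two facts from Floquet
theory; see \cite[Chapters 5 and 7]{Te}. First, the Lyapunov exponent is given
by the Thouless formula
\begin{equation}\label{thouless}
 \gamma(x)=\tau\log|x-L|-\av{\log a},\qquad\text{and}\qquad\gamma(x)\geq0.
\end{equation}
Second, for large $|z|$ the larger Floquet multiplier at energy $z+z^{-1}$ is
$z^Ne^{N\Phi(z)}$, where
\[
 \Phi(z)=\tau\log(1+z^{-2}-z^{-1}L)-\av{\log a}.
\]
Set $y=z-z^{-1}$. For $m\geq0$ we define, integrating over a large circle,
\begin{equation}\label{defH}
 \cH_m=\frac1{2\pi i}\oint(iy)^{2m+2}\Phi(z)\frac{\dd z}z .
\end{equation}

\begin{proposition}\label{prop-sumrule}
There is an even polynomial $\phi_m$ of degree $2m+2$ such that
\begin{equation}\label{localH}
 \cH_m=\tau\phi_m(L)-\binom{2m+2}{m+1}\av{\log a}.
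\end{equation}
In particular $\cH_0=\av{\frac12p^2+V_T(r)}$, and
$\frac{\dd}{\dd t}\cH_m=\mathrm d\cH_m(u)[P(u)]$ along \eqref{fpu}. Moreover,
\begin{equation}\label{sumrule}
 \cH_m=I_m+\tau\psi_m(L),\qquad
 I_m=\frac1\pi\int_{-2}^2(4-x^2)^{m+1/2}\gamma(x)\dd x\geq0,
\end{equation}
where $\psi_m=0$ on $[-2,2]$ and
$\psi_m(\lambda)=(-1)^m\int_2^{|\lambda|}(x^2-4)^{m+1/2}\dd x$ otherwise.
\end{proposition}

\begin{proof}
These are versions per site of the sum rules in \cite{KS,NPVY}. Expanding the
logarithm in $z^{-1}$ gives \eqref{localH}, with $\phi_0=\frac12\lambda^2-1$.
Both terms of \eqref{localH} are conserved by the Toda flow, which gives the
time derivative. For $|\lambda|\leq2$ we move the contour to $|z|=1$ and find
\[
 \phi_m(\lambda)=\frac1\pi\int_{-2}^2(4-x^2)^{m+1/2}\log|x-\lambda|\dd x .
\]
The principal value of $\frac1\pi\int_{-2}^2\sqrt{4-x^2}\,(\lambda-x)^{-1}\dd x$
is $\lambda$ for $|\lambda|\leq2$ and $\lambda-\sqrt{\lambda^2-4}$ for
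$\lambda>2$. Since $(4-x^2)^m-(4-\lambda^2)^m$ is divisible by $\lambda-x$, the
difference of the two sides of the last display has derivative
$(4-\lambda^2)^m\sqrt{\lambda^2-4}$ for $\lambda>2$. This difference is
therefore $\psi_m$, and \eqref{thouless} gives \eqref{sumrule}.
\end{proof}

The first term in \eqref{localH} is the average of a polynomial of degree at
most $2m+2$ in finitely many translates of $u$. Let $\cH_{m,k}$ be the part of
$\cH_m$ of degree $k$ in $u$. The next result is the lattice counterpart of the
multiplier bound in \cite{WZ}.

\begin{theorem}\label{thm-mult}
We have $\cH_{m,0}=\cH_{m,1}=0$ and $\cH_{m,2}=\frac12\norm{D^mu}_2^2$. For
$k\geq3$,
\[
 \cH_{m,k}(u)=\sum_{\xi_1+\dots+\xi_k\in2\pi\Z}
 h_{m,k}(\xi)\bigl[\wh u(\xi_1),\dots,\wh u(\xi_k)\bigr],
\]
where $h_{m,k}$ is a trigonometric polynomial, independent of $N$, with values
in the $k$-linear forms on $\C^2$.

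For each $A\geq1$ there is a constant $C$, depending only on $A$, such that the
following holds. Let $\sigma\geq1$ and $3\leq k\leq A\sigma$. Let
$\xi_j=\eta_j+\zeta_j$ with $\eta_j\in\R$, $\zeta_j\in\C$,
$\sum\eta_j\in2\pi\Z$, $\sum\zeta_j=0$ and $\sum|\zeta_j|\leq Ak/\sigma$. Then
for all $m\geq0$,
\begin{equation}\label{mult}
 |h_{m,k}(\xi)|\leq C^k\sigma^{2k-4}
 \Bigl(\frac12\sum_{j=1}^k\omega(\eta_j)+\frac{Ck}\sigma\Bigr)^{2m}.
\end{equation}
\end{theorem}

\subsection{Proof of the multiplier bound}

\begin{proof}[Proof of Theorem \ref{thm-mult}]
\textbf{Step 1.} We derive a contour formula. The substitution
$a_n\psi_{n+1}/\psi_n=z(1+\rho_n)$ turns $L\psi=(z+z^{-1})\psi$ into the Riccati
equation
\begin{equation}\label{riccati}
 z\rho-z^{-1}\rho_-=-p-z^{-1}v_--p\rho_--z\rho\rho_- .
\end{equation}
The left side has symbol $d(\xi)=z-z^{-1}e^{-i\xi}$, and
\begin{equation}\label{dd}
 d(0)=y,\qquad d(\xi)d(-\xi)=y^2+4\sin^2(\xi/2).
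\end{equation}
For $|z|\neq0,1$ and small $u$, equation \eqref{riccati} has a unique small
periodic solution $\rho=\sum_{k\geq1}\rho^{(k)}$, with $\rho^{(k)}$ of degree
$k$. It gives a Floquet solution with multiplier $z^Ne^{N\Phi(z)}$, where
\begin{equation}\label{Phi}
 \Phi(z)=\av{\log(1+\rho)}-\tfrac12\av{\log(1+v)}.
\end{equation}
For large $|z|$ this is the function $\Phi$ introduced above. The parameters $z$
and $1/z$ give the two Floquet multipliers at the same energy. Their product is
$1$, so $\Phi(1/z)=-\Phi(z)$. Hence \eqref{defH} is half the integral over the
boundary of a large annulus.

The part $\Phi_k$ of degree $k$ is rational in $z$. Apart from $0$ and $\infty$,
its symbol has poles only where $d(S)=0$ for a partial sum $S$ of the
frequencies. Thus $\cH_{m,k}$ has the multiplier
\begin{equation}\label{contour}
 h_{m,k}(\xi)=\frac1{4\pi i}\int_{\Gamma}(iy)^{2m+2}\Phi_k(z;\xi)\frac{\dd z}z,
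 \qquad\Gamma=\partial\{z:|y|<R\},
\end{equation}
for any $R$ larger than all the numbers $|2\sin(S/2)|$. Computing the integral
by residues at $0$ and $\infty$ shows that it is a trigonometric polynomial.

\textbf{Step 2.} We compute the terms of degree at most two. With
$x=z+z^{-1}$, equations \eqref{riccati} and \eqref{Phi} give $\Phi_0=0$,
$\Phi_1=-\av p/y-x\av v/(2y)$ and
\[
 \Phi_2=-\frac x{2y}\sum_\xi\frac{|\wh v(\xi)|^2+|\wh p(\xi)|^2}{y^2+\omega(\xi)^2}
 +\frac x{4y}\av{v^2}+(\text{terms bilinear in $v$ and $p$}).
\]
The bilinear terms do not contribute to $\cH_m$. Indeed, $\phi_m$ is even and
$L(v,-p)$ is unitarily equivalent to $-L(v,p)$, so $\cH_m$ is even in $p$. After
multiplication by $y^{2m+2}$, neither $\Phi_1$ nor $x/(4y)$ has a pole inside
$\Gamma$. Since $x\dd z/z=\dd y$, the remaining term contributes
$\frac12\sum\omega^{2m}|\wh u|^2$ to \eqref{defH}.

\textbf{Step 3.} We describe $\Phi_k$ for $k\geq3$. By induction on
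\eqref{riccati}, the symbol of $\rho^{(k)}$ is a sum of at most $C^k$ terms. Up
to sign, each is a product of at most $2k$ factors $z^{\pm1}$, at most $2k$
phases $e^{-iS}$, and at most $2k-1$ factors $1/d(S)$. In one of the latter,
which we call the outer factor, $S$ is the sum of all $k$ frequencies. Average
\eqref{riccati} to express $\av{\rho^{(k)}}$, and expand \eqref{Phi}. This
writes $\Phi_k$ as a combination, with at most $C^k$ bounded coefficients, of
terms of the following types:
\begin{itemize}
\item[(a)] $y^{-1}z\av{\rho^{(j)}\rho_-^{(k-j)}}$ and $\av{\rho^{(j)}\rho^{(k-j)}}$;
\item[(b)] $y^{-1}\av{p\rho_-^{(k-1)}}$ and
$\av{\rho^{(k_1)}\cdots\rho^{(k_l)}}$, with $l\geq3$ and $\sum k_i=k$;
\item[(c)] $\av{v^k}$, which contributes nothing to \eqref{contour}.
\end{itemize}

\textbf{Step 4.} We estimate the integral. Let
$\Omega=\min\{2,\frac12\sum\omega(\eta_j)\}$. The function $\omega$ is
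subadditive, and it takes the same value on complementary partial sums of the
$\eta_j$. That value is therefore at most $\Omega$. Since
$\sum|\zeta_j|\leq Ak/\sigma\leq A^2$, we can choose $R=\Omega+Ck/\sigma$ with
\[
 |2\sin(S/2)|\leq R-1/\sigma
\]
for every partial sum $S$ of the $\xi_j$. Then $R\leq C$, and $|z|^{\pm1}\leq C$
on $\Gamma$. On $\Gamma$ we also have $|d(-S)|\leq|y|+C|1-e^{iS}|\leq CR$. So
\eqref{dd} gives
\begin{equation}\label{lowerd}
 |d(S)d(-S)|\geq R/\sigma,\qquad |d(S)|\geq c/\sigma .
\end{equation}

The number $|d(S)|$ is comparable to the distance from $z$ to
$\{\pm e^{-iS/2}\}$. As $\Gamma$ is a real algebraic curve of degree four, its
length inside any disc of radius $s$ is at most $Cs$. Hence
$\int_\Gamma|d(S)|^{-2}|\mathrm dz|\leq C\sigma$. By Cauchy--Schwarz, for
$n\geq2$ a product of at most $n$ factors $1/|d(S)|$ has integral at most
$C^n\sigma^{n-1}$.

Now multiply the terms of Step 3 by $y^2$. A term of type (b) has a bounded
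prefactor and at most $2k-3$ factors $1/d(S)$, so its integral is at most
$C^k\sigma^{2k-4}$. A term of type (a) has a prefactor $O(R)$, and its two outer
factors have product $1/(d(S)d(-S))$. By \eqref{lowerd}, these together are
$O(\sigma)$. At most $2k-4$ factors remain, and we obtain the same bound. Since
$|y|^{2m}=R^{2m}$ on $\Gamma$, this proves \eqref{mult}.
\end{proof}

\subsection{Hamiltonians of fixed order}

\begin{lemma}\label{lem-structure}
For $m\geq1$,
\[
 \cH_m=\tfrac12\norm{D^mu}_2^2+\sum_{k=3}^{m+2}\cH_{m,k}+\av{Q_m}+\av{\ell_m(v)}.
\]
Here $\cH_{m,k}$ is a finite linear combination of averages
$\av{\prod_{i=1}^kD^{j_i}u^{(i)}}$, where each $u^{(i)}$ is a translate of $v$
or $p$, $\sum j_i=2(m+2-k)$, and $j_i\leq m-1$. The polynomial $Q_m$ in
translates of $u$ has only monomials of degree at least $m+3$. The function
$\ell_m$ is $O(v^{m+3})$ at $0$ and satisfies $\ell_m(v)\geq-C|v|^{m+3}$ on
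$(-1,8]$. None of these objects depends on $N$.
\end{lemma}

\begin{proof}
Take $\eta=0$ and $\sigma=1/\max|\xi_j|$ in \eqref{mult}. It shows that
$h_{m,k}$ vanishes to order $2(m+2-k)$ at the origin. As a Laurent polynomial in
$e^{i\xi_1},\dots,e^{i\xi_{k-1}}$, it therefore lies in the ideal generated by
the products of $2(m+2-k)$ factors $e^{i\xi_j}-1$. Summation by parts makes each
$j_i$ at most half the total. The remaining statements follow from
\eqref{localH}, with $\ell_m$ a positive multiple of the Taylor remainder of
$-\log(1+v)$.
\end{proof}

We shall use the discrete Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
 \norm{D^jf}_{q_j}\leq C\norm{D^mf}_2^{j/m}\norm f_q^{1-j/m},\qquad
 \frac1{q_j}=\frac j{2m}+\frac{1-j/m}q,\quad 2\leq q\leq\infty.
\end{equation}
Its constant is independent of $N$: summation by parts and H\"older's inequality
give $\norm{D^jf}_{q_j}^2\leq C\norm{D^{j-1}f}_{q_{j-1}}\norm{D^{j+1}f}_{q_{j+1}}$,
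and one iterates. Let $G$ be analytic with $G(v)=O(v^l)$, $l\geq1$. The case
$q=\infty$ and the Leibniz rule, applied to the power series of $G$, give for
small $\norm v_\infty$
\begin{equation}\label{moser}
 \norm{D^mG(v)}_2\leq C\norm v_\infty^{l-1}\norm{D^mv}_2 .
\end{equation}
For $q=m+2$ we have $q_j=(2m+4)/(j+2)$. Thus $\sum1/q_{j_i}=1$ for each product
in Lemma \ref{lem-structure}, and the inequalities of H\"older and Young yield
\begin{equation}\label{young}
 \sum_{k=3}^{m+2}|\cH_{m,k}|\leq\tfrac14\norm{D^mu}_2^2+C\norm u_{m+2}^{m+2}.
\end{equation}

\section{Coercivity independent of the length of the chain}\label{sec-coercive}

Sobolev embedding would bound the last term of \eqref{young} only with a loss of
a power of $N$. We use the positivity of the Lyapunov exponent instead. The
underlying principle is the one behind Glaeser's inequality \cite{Gl}: a
nonnegative function is not small where its gradient is large.

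\begin{proposition}\label{prop-coercive}
Let $m\geq1$ and $M_1\geq1$. If $\norm L\leq2+M_1\mu^2$ and
$\cH_0\leq M_1\mu^4$, then
\begin{equation}\label{coercive}
 \norm{D^mu}_2^2+\norm u_{m+2}^{m+2}+\mu^{2m+4}\leq C\cH_m+C'\mu^{2m+4},
\end{equation}
where $C,C'$ depend only on $m$ and $M_1$.
\end{proposition}

\begin{proof}
Since $\norm L\leq3$, we have $a_n\leq3$ and $|p_n|\leq3$. Hence $u$ is bounded,
$|a-1|\leq|v|\leq4|a-1|$, and $\norm u_2^2\leq C\cH_0$. On the spectrum of $L$
we have $|\psi_m|\leq C\mu^{2m}\psi_0$. Using \eqref{sumrule} at orders $m$ and
$0$, we get
\begin{equation}\label{Im}
 I_m\leq\cH_m+C\mu^{2m+4}.
\end{equation}
Let $\kappa_0=2\sqrt{M_1}\,\mu$ and $\kappa_0\leq\kappa\leq\frac12$, so that
$\norm L\leq2+\kappa^2/4$. Put
\[
 G_\kappa(\lambda)=\sum_\pm(2+\kappa^2\pm\lambda)^{-1},\qquad
 G_n=G_\kappa(L)_{nn}+G_\kappa(L)_{n+1,n+1}.
\]

\textbf{Step 1.} Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$
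and to $1$ on $[2,\infty)$. We show that
\begin{equation}\label{glaeser}
 \cF_\kappa:=\frac1\pi\int_{-2}^2\chi\Bigl(\frac{4-x^2}{\kappa^2}\Bigr)
 \sqrt{4-x^2}\,\gamma(x)\dd x
 \geq c\kappa^2\bigl\langle(|u_n|-C\kappa^2-C\kappa^3G_n)_+\bigr\rangle .
\end{equation}
Let $w(x)=\frac1\pi\bigl(1-\chi((4-x^2)/\kappa^2)\bigr)\sqrt{(4-x^2)_+}$. By
\eqref{thouless} and \eqref{sumrule}, for every periodic Jacobi operator,
\[
 \cF_\kappa=\cH_0-\tau g(L)+e_\kappa\av{\log a},\qquad
 g=\psi_0+w*\log|\cdot|,\qquad e_\kappa=\int w=O(\kappa^3).
\]
The function $g$ is smooth, because it is $\phi_0$ minus the logarithmic
potential of a smooth density. Near each of $\pm2$, the function $w/\kappa$ is
supported in $[0,1]$ and bounded in $C^{1/2}$ as a function of
$(2-|x|)/\kappa^2$. Estimating its Hilbert transform, and noting that
$\psi_0'=O(\kappa)$ in the range below, we obtain
\begin{equation}\label{gprime}
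 |g'(\lambda)|\leq C\kappa^3G_\kappa(\lambda),\qquad|\lambda|\leq2+\kappa^2/2 .
\end{equation}
The gradient of $\cF_\kappa$ is given by
\begin{equation}\label{grad}
 N\partial_{p_n}\cF_\kappa=p_n-g'(L)_{nn},\qquad
 N\partial_{a_n}\cF_\kappa=2a_n-\frac{2-e_\kappa}{a_n}-2g'(L)_{n,n+1}.
\end{equation}

Call a coordinate $p_n$ or $a_n-1$ \emph{large} if its modulus is at least
$C_1(\kappa^2+\kappa^3G_n)$. Move all large coordinates towards zero, at equal
speed, by the amount $\kappa^2/12$. The operators $L'$ on this path satisfy
$\norm{L'-L}\leq\kappa^2/4$. Hence
$2+\kappa^2\pm L'\geq\frac12(2+\kappa^2\pm L)$ and
$G_\kappa(L')\leq2G_\kappa(L)$. By \eqref{gprime} and Cauchy--Schwarz, the
matrix elements of $g'(L')$ in \eqref{grad} are $O(\kappa^3G_n)$.

Choose $C_1$ large. Then along the whole path, the derivative \eqref{grad} in a
large coordinate has the sign of that coordinate and at least half its initial
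modulus. So $\cF_\kappa$ decreases by at least $c\kappa^2/N$ times the sum of
the moduli of the large coordinates. It is still nonnegative at the end of the
path, because $\gamma\geq0$. This proves \eqref{glaeser}.

\textbf{Step 2.} Let
$\cM_n=\sup_{l\geq0}(2l+1)^{-1}\sum_{|j-n|\leq l}|u_j|$. We show that
\begin{equation}\label{green}
 \kappa^2G_n\leq C(\kappa+\sqrt{\cM_n}).
\end{equation}
Since $\cM_{n+1}\leq3\cM_n$ and $-L(v,p)$ is equivalent to $L(v,-p)$, it
suffices to treat $(2+\kappa^2-L)^{-1}_{nn}$. Put
$\beta_n=\kappa+C_2\sqrt{\cM_n}$. For $s\geq-\kappa^2/2$ we have
$\kappa^2/(\kappa^2+s)\leq2\min\{1,\beta_n^2/(\beta_n^2+s)\}$. So we may assume
$\beta_n\leq1/10$, and it is enough to prove
$(2+\beta_n^2-L)^{-1}_{nn}\leq C/\beta_n$.

Let $Q$ be the quadratic form of $2+\beta_n^2-L$. It satisfies
$Q(f)\geq\frac12\beta_n^2\norm f_{\ell^2}^2$. Choose $\chi_1^2+\chi_2^2=1$ with
$\chi_1(n)=1$, $|D\chi_i|\leq C\beta_n$, and $\chi_1$ supported in
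$|j-n|\leq1/\beta_n$. For real $f$,
\[
 Q(\chi_1f)\leq Q(\chi_1f)+Q(\chi_2f)
 =Q(f)+\sum_{i,j}a_j(D\chi_i)_j^2f_jf_{j+1}\leq CQ(f).
\]
For $\varphi=\chi_1f$ we have on the other hand
\[
 Q(\varphi)\geq\norm{D\varphi}_{\ell^2}^2+\beta_n^2\norm\varphi_{\ell^2}^2
 -C\beta_n^{-1}\cM_n\norm\varphi_\infty^2
 \geq\beta_n(1-C/C_2^2)\norm\varphi_\infty^2 .
\]
For large $C_2$ this gives $|f_n|^2\leq CQ(f)/\beta_n$ for all $f$, which is the
required bound on the resolvent.

\textbf{Step 3.} Let $\kappa_n^*=c_1|u_n|/\sqrt{\cM_n}$ with $c_1$ small; we may
assume $u\neq0$. Since $|u_n|\leq\cM_n$, we have $\kappa_n^*\leq\frac12$. By
\eqref{green}, the positive part in \eqref{glaeser} is at least $|u_n|/2$
whenever $\kappa\leq\kappa_n^*$. Multiply \eqref{glaeser} by $\kappa^{2m-1}$ and
integrate over $[\kappa_0,\frac12]$. The integrand of $\cF_\kappa$ vanishes
unless $\kappa^2\leq4-x^2$, so the left side gives at most $I_m$. Therefore
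\[
 \av{|u|^{2m+3}\cM^{-m-1}}\leq CI_m+C\kappa_0^{2m+2}\av{|u|}
 \leq C(I_m+\mu^{2m+4}).
\]
By H\"older's inequality,
\[
 \av{|u|^{m+2}}\leq\av{|u|^{2m+3}\cM^{-m-1}}^{\frac{m+2}{2m+3}}
 \av{\cM^{m+2}}^{\frac{m+1}{2m+3}}.
\]
The Hardy--Littlewood inequality gives $\av{\cM^{m+2}}\leq C\av{|u|^{m+2}}$, and
hence $\av{|u|^{m+2}}\leq C(I_m+\mu^{2m+4})$. Finally, Lemma \ref{lem-structure}
and \eqref{young} give $\norm{D^mu}_2^2\leq4\cH_m+C\av{|u|^{m+2}}$. Together
with \eqref{Im}, these bounds prove \eqref{coercive}.
\end{proof}

\section{The analytic energy}\label{sec-energy}

\subsection{Multilinear estimates}

For $\sigma\geq1$ let
\[
 \norm f_{\sigma,s}^2=\sum_\xi(1+\sigma\omega)^{2s}e^{2\sigma\omega}|\wh f(\xi)|^2,
 \qquad c_m(\sigma)=\frac{(2\sigma)^{2m}}{(2m)!}.
\]
We also need an analytic supremum norm, modelled on the Sj\"ostrand class
\cite{Sj}:
\[
 |f|_\sigma=\inf\sum_j(1+\sigma\omega(\eta_j))e^{\sigma\omega(\eta_j)}\norm{g_j}_\infty .
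\]
The infimum is over all finite decompositions $f=\sum_je^{i\eta_jn}g_j$ with
$\eta_j\in\frac{2\pi}N\Z$ and $\wh g_j$ supported in $[-1/\sigma,1/\sigma]$. We
have
\begin{gather}
 \norm f_\infty\leq|f|_\sigma\leq\sqrt N\norm f_{\sigma,1},\label{n1}\\
 |f|_\sigma\leq C^j\norm f_\infty\quad
 \text{if $\wh f$ is supported in $[-j/\sigma,j/\sigma]$, $j\geq1$},\label{n2}\\
 \norm{fg}_{\sigma,s}\leq C\norm f_{\sigma,s}|g|_\sigma\quad\text{if }|s|\leq1.\label{n3}
\end{gather}
For the upper bound in \eqref{n1}, decompose $f$ into single modes. For
\eqref{n2}, use a smooth partition of unity in frequency at scale $1/\sigma$.
For \eqref{n3}, first suppose that $\wh g$ is supported in
$[-1/\sigma,1/\sigma]$, and cut $\wh f$ into intervals of length $1/\sigma$. The
products with $g$ are almost orthogonal, and the weight varies by a bounded
factor on the spectrum of each. Multiplication by $e^{i\eta n}$ then costs at
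most $(1+\sigma\omega(\eta))e^{\sigma\omega(\eta)}$.

\begin{lemma}\label{lem-multi}
Let $w_m=0$ for $m>10\sigma$, and let $\Lambda_k$ be the symmetric $k$-linear
form of $\sum_mw_m\cH_{m,k}$, where $k\geq2$. Then
\begin{equation}\label{multi}
 |\Lambda_k(f_1,\dots,f_k)|\leq C^k\sigma^{2k-4}
 \norm{f_1}_{\sigma,s_1}\norm{f_2}_{\sigma,s_2}\prod_{j=3}^k|f_j|_\sigma
\end{equation}
with an absolute constant $C$, in each of the following cases:
\begin{itemize}
\item[(i)] $|w_m|\leq c_m(\sigma)$ for all $m$, and $s_1=-s_2\in[-\frac12,\frac12]$;
\item[(ii)] $|w_m|\leq2m\,c_m(\sigma)$ for all $m$, and $s_1=s_2=\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
The case $k=2$ is the Cauchy--Schwarz inequality. If $k>30\sigma$, then $k>2m+2$
whenever $w_m\ne0$, so only the logarithm in \eqref{localH} contributes. It
gives $\av{v^k}$ with a coefficient of size at most
$C\sigma e^{4\sigma}\leq C^k$, and \eqref{multi} follows from \eqref{n1}.

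Let $3\leq k\leq30\sigma$. We may assume $f_j=e^{i\eta_jn}g_j$ for $j\geq3$, as
in the definition of $|\cdot|_\sigma$. Let $\partial$ be the Fourier multiplier
with symbol $\xi$. Bernstein's inequality gives
$\norm{\partial^lg_j}_\infty\leq(C_0/\sigma)^l\norm{g_j}_\infty$ with an
absolute $C_0\geq1$. Put $\eta=\sum_{j\geq3}\eta_j$, and write the frequencies
as
\[
 \xi_1=\xi,\qquad\xi_j=\eta_j+\zeta_j\ \ (j\geq3),\qquad
 \xi_2=-\xi-\eta-\sum_{j\geq3}\zeta_j .
\]
Consider case (i). On the polydisc $|\zeta_j|\leq2C_0/\sigma$, summing
\eqref{mult} over $m$ bounds the multiplier of $\Lambda_k$ by
\[
 W(\xi)=C^k\sigma^{2k-4}
 \exp\Bigl(\sigma\omega(\xi)+\sigma\omega(\xi+\eta)+\sigma\sum_{j\geq3}\omega(\eta_j)\Bigr).
\]
Its Taylor coefficients in $\zeta$ therefore satisfy
$|h_l(\xi)|\leq(\sigma/2C_0)^{|l|}W(\xi)$, where $l=(l_3,\dots,l_k)$. Working
with one choice of components of the $f_j$ at a time, we have
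\[
 \Lambda_k(f_1,\dots,f_k)=\sum_l\sum_\xi h_l(\xi)\,\wh f_1(\xi)\,
 \Bigl(f_2\prod_{j\geq3}\partial^{l_j}g_j\Bigr)^{\wedge}(-\xi-\eta).
\]
The ratio of $1+\sigma\omega(\xi)$ and $1+\sigma\omega(\xi+\eta)$, in either
order, is at most $\Pi=\prod_{j\geq3}(1+\sigma\omega(\eta_j))$. Now apply
Cauchy--Schwarz in $\xi$, then \eqref{n3}, and use $\sum_l2^{-|l|}=2^{k-2}$.
This gives \eqref{multi}.

In case (ii) we use $\sum2m\,c_m(\sigma)R^{2m}\leq2\sigma Re^{2\sigma R}$. This
multiplies $W(\xi)$ by at most
$Ck\,\Pi\,(1+\sigma\omega(\xi))^{1/2}(1+\sigma\omega(\xi+\eta))^{1/2}$, and the
same argument applies.
\end{proof}

\subsection{The energy of the tail}

Fix $K\geq1$ and an integer $J$ with $J\delta\geq20\nu(K+3)$. From now on
constants may depend on $J$. Set
\begin{equation}\label{param}
 b=\mu^{2-\delta/(8\nu)},\qquad\xi_0=\mu^{1-\delta/4},\qquad
 \sigma_*=\mu^{-1+\delta/2},\qquad\vartheta=(\sigma_*\xi_0)^J=\mu^{J\delta/4}.
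\end{equation}
Note that $\sigma_*^2b\leq\xi_0^{-2}b\to0$ as $\mu\to0$. For
$\sigma_*/2\leq\sigma\leq\sigma_*$ define
\[
 \cE_\sigma=\sum_{J\leq m\leq5\sigma_*}c_m(\sigma)\cH_m .
\]
This functional is conserved by the Toda flow. Split $u=u^\flat+u^\sharp$, where
$\wh{u^\flat}=\chi_0(\xi/\xi_0)\wh u$. Here $\chi_0:\R\to[0,1]$ is smooth and
even, equals $1$ on $[-\frac12,\frac12]$, and is supported in $[-1,1]$.

\begin{proposition}\label{prop-energy}
Suppose that $N\leq\mu^{-K}$ and
\begin{equation}\label{boot}
 \norm u_\infty\leq b,\qquad\norm{u^\sharp}_{\sigma,0}\leq\mu^{K+3}.
\end{equation}
Then $|u|_\sigma\leq Cb$, and with $\Delta=\vartheta^2+\norm{u^\sharp}_2^2$,
\begin{gather}
 c\norm{u^\sharp}_{\sigma,0}^2-C\Delta\leq\cE_\sigma(u)
 \leq C\norm{u^\sharp}_{\sigma,0}^2+C\Delta,\label{e1}\\
 \sigma\partial_\sigma\cE_\sigma(u)\geq c\norm{u^\sharp}_{\sigma,1/2}^2-C\Delta,\label{e2}\\
 \bigl|\mathrm d\cE_\sigma(u)[P(u)]\bigr|
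 \leq C\sigma^{-1}b^{\nu-1}\norm{u^\sharp}_{\sigma,1/2}^2+C\vartheta^2.\label{e3}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{n1}, \eqref{n2} and \eqref{boot},
$|u^\flat|_\sigma+|u^\sharp|_\sigma\leq Cb$. Let $\Lambda_k$ and $\Lambda_k'$ be
the $k$-linear forms of $\cE_\sigma$ and $\sigma\partial_\sigma\cE_\sigma$. They
fall under cases (i) and (ii) of Lemma \ref{lem-multi}, respectively.

\textbf{Step 1.} We bound the terms with at most one factor of high frequency.
Suppose that $\wh f_i$ is supported in $[-j_i\xi_0,j_i\xi_0]$ for $i\geq2$,
where $j_i\geq1$, and let $j=\sum j_i$. We claim that
\begin{equation}\label{low}
 (|\Lambda_k|+|\Lambda_k'|)(f_1,\dots,f_k)\leq\vartheta^2C^j\xi_0^{4-2k}
 \norm{f_1}_2\norm{f_2}_2\prod_{i\geq3}\norm{f_i}_\infty .
\end{equation}
Only the modes $|\xi|\leq j\xi_0$ of $f_1$ contribute. For $m\geq J$ we have
$(1+2m)c_m(\sigma)\leq C\vartheta^2c_m(1/\xi_0)$. So \eqref{low} follows from
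Lemma \ref{lem-multi}(i) and \eqref{n2}, both used with $1/\xi_0$ in place of
$\sigma$.

\textbf{Step 2.} We prove \eqref{e1} and \eqref{e2}. Insert
$u=u^\flat+u^\sharp$ in the terms of degree $k\geq3$. By \eqref{low}, those with
at most one factor $u^\sharp$ sum to $O(\vartheta^2)$. In the others, put two
factors $u^\sharp$ in the first two places of \eqref{multi}. Their sum is at
most
\[
 \norm{u^\sharp}_{\sigma,s}^2\sum_{k\geq3}C^k(\sigma^2b)^{k-2}
 =o(1)\norm{u^\sharp}_{\sigma,s}^2,
\]
with $s=0$ for $\cE_\sigma$ and $s=\frac12$ for
$\sigma\partial_\sigma\cE_\sigma$.

The quadratic part of $\cE_\sigma$ is $\frac12\sum w(\omega)|\wh u|^2$, where
$w(\omega)=\sum_{J\leq m\leq5\sigma_*}c_m(\sigma)\omega^{2m}$. For
$\omega\leq2$, the terms $m>5\sigma_*$ of the series of $\cosh(2\sigma\omega)$
sum to at most $2^{-10\sigma_*}\cosh(4\sigma\omega)=o(1)e^{2\sigma\omega}$. The
same holds for the differentiated series. Therefore
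\[
 ce^{2\sigma\omega}-C\leq w\leq e^{2\sigma\omega},\qquad
 \sigma\partial_\sigma w\geq c(1+\sigma\omega)e^{2\sigma\omega}-C .
\]
Also $w$ and $\partial_\sigma w$ are nonnegative,
$|\wh{u^\sharp}|\leq|\wh u|$, and $w\leq C\vartheta^2$ for $|\xi|\leq\xi_0$.
These facts give \eqref{e1} and \eqref{e2}.

\textbf{Step 3.} We prove \eqref{e3}. We have
$\mathrm d\cE_\sigma(u)[P]=\sum_kk\Lambda_k(P,u,\dots,u)$. Write
$P(u)=P(u^\flat)+P'$. In the power series of $P(u^\flat)$, the term of degree
$j\geq\nu$ has spectrum in $[-j\xi_0,j\xi_0]$ and supremum norm at most
$\xi_0(Cb)^j$. Using \eqref{n2} for this series and \eqref{n3} for the series of
$\cR(v)-\cR(v^\flat)$, we find
\[
 |P(u^\flat)|_\sigma\leq C\xi_0b^\nu,\qquad
 \norm{P'}_{\sigma,-1/2}\leq\sigma^{-1}\norm{\cR(v)-\cR(v^\flat)}_{\sigma,1/2}
 \leq C\sigma^{-1}b^{\nu-1}\norm{u^\sharp}_{\sigma,1/2}.
\]
Again insert $u=u^\flat+u^\sharp$. There are three kinds of terms.
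\begin{itemize}
\item Terms with at most one factor among $P'$ and $u^\sharp$ sum to
$O(\vartheta^2)$, by \eqref{low}.
\item For terms containing $P'$ and some $u^\sharp$, apply \eqref{multi} with
$f_1=P'$, $f_2=u^\sharp$ and $s_1=-\frac12$. They sum to at most the first term
on the right of \eqref{e3}.
\item The remaining terms contain $P(u^\flat)$ and at least two factors
$u^\sharp$. Put two of the latter in the first two places. The sum is at most
$C\sigma^2\xi_0b^\nu\norm{u^\sharp}_{\sigma,0}^2$, and
$\sigma^2\xi_0b\leq\sigma^{-1}$.\qedhere
\end{itemize}
\end{proof}

\section{Persistence of the packet}\label{sec-proof}

By time reversibility it suffices to consider $t\geq0$. For a datum in
$\cP(\mu,M)$, the sequence $u(0)$ has the same form as $(r,p)(0)$, with another
constant $M$. Cauchy's estimates and a shift of contour give
\[
 \norm{D^ju(0)}_\infty\leq C_j\mu^{j+2},\qquad|\wh u(0,\xi)|\leq Ce^{-c|\xi|/\mu}.
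\]
With Lemma \ref{lem-structure}, this implies for each fixed $j\geq0$
\begin{equation}\label{init}
 \norm{L(0)}\leq2+C\mu^2,\qquad|\cH_j(u(0))|\leq C_j\mu^{2j+4}.
\end{equation}

\subsection{Chains of polynomial length}

\begin{proposition}\label{prop-poly}
For each $K\geq1$, Theorem \ref{thm-fpu} holds for $N\leq\mu^{-K}$, with
constants that also depend on $K$. Moreover, $\norm{u(t)}_\infty\leq b$ for
$|t|\leq T$. If $V=V_T$, the same conclusions hold for all $t$.
\end{proposition}

\begin{proof}
Choose $J\geq m$ in Section \ref{sec-energy} and let
$\sigma(t)=\sigma_*(1-t/(2T))$. As in \cite{KM}, the decrease of $\sigma$ will
absorb the derivative in $P$. At $t=0$ we have $\norm u_\infty\leq C\mu^2$, and
$\norm{u^\sharp}_{\sigma_*,0}$ is smaller than any power of $\mu$. Suppose that
\eqref{boot} holds with $\sigma=\sigma(t)$ on $[0,T']$, where $T'\leq T$. We
show that it then holds there with both right sides halved. By continuity, the
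solution then exists and satisfies \eqref{boot} on $[0,T]$.

\textbf{Step 1.} We check the hypotheses of Proposition \ref{prop-coercive}. Let
$\xi_1=\mu^{1-3\delta/4}$. By \eqref{boot}, the Fourier coefficients of $u$ with
$|\xi|\geq\xi_1$ have absolute sum at most $\sqrt Ne^{-c\sigma_*\xi_1}$, which
is smaller than any power of $\mu$. Bernstein's inequality therefore gives
\begin{equation}\label{bern}
 \norm{D^{j+1}v}_q\leq C\xi_1\bigl(\norm{D^jv}_q+\mu^{J+2}\bigr),
 \qquad0\leq j\leq J,\quad2\leq q\leq\infty .
\end{equation}
In particular $\norm P_\infty\leq Cb^\nu\xi_1$. By \eqref{param},
\begin{equation}\label{small}
 Tb^\nu\xi_1=\mu^{2+\delta/8},\qquad Tb^{\nu-1}\xi_1\leq\mu^{\delta/8}.
\end{equation}
So \eqref{normL} and \eqref{init} give $\norm{L(t)}\leq2+C\mu^2$. The conserved
energy $\av{\frac12p^2+V(r)}$ is comparable to $\cH_0$ when
$\norm u_\infty\leq b$. Hence $\cH_0\leq C\mu^4$.

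\textbf{Step 2.} We propagate $\cH_J$. Let $\Theta^{2J+4}$ denote the right side
of \eqref{coercive} at order $J$. By \eqref{coercive}, \eqref{moser} and
\eqref{bern},
\[
 \norm{D^JP}_2\leq Cb^{\nu-1}\xi_1\Theta^{J+2},\qquad
 \norm P_{J+2}\leq Cb^{\nu-1}\xi_1\Theta^2 .
\]
With $q_j=(2J+4)/(j+2)$, inequality \eqref{GN} gives for $0\leq j\leq J$
\[
 \norm{D^ju}_{q_j}\leq C\Theta^{j+2},\qquad
 \norm{D^jP}_{q_j}\leq Cb^{\nu-1}\xi_1\Theta^{j+2}.
\]
Differentiate the decomposition in Lemma \ref{lem-structure} in the direction
$P$. The term $\av{\ell_J(v)}$ does not contribute, because the first component
of $P$ is zero. H\"older's inequality then gives
\[
 \Bigl|\frac{\dd}{\dd t}\Theta^{2J+4}\Bigr|=C\bigl|\mathrm d\cH_J(u)[P]\bigr|
 \leq Cb^{\nu-1}\xi_1\Theta^{2J+4}.
\]
By \eqref{init}, \eqref{small} and Gronwall's lemma, $\Theta\leq C\mu$ on
$[0,T']$. Consequently
\begin{equation}\label{sob}
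 \norm{D^Ju}_2\leq C\mu^{J+2},\qquad\norm{u^\sharp}_2\leq C\vartheta,\qquad
 \norm u_\infty\leq N^{1/(J+2)}\norm u_{J+2}\leq C\mu^{2-K/(J+2)}.
\end{equation}
The last quantity is at most $b/2$, by the choice of $J$.

\textbf{Step 3.} We propagate the analytic energy. By \eqref{sob}, we have
$\Delta\leq C\vartheta^2$ in Proposition \ref{prop-energy}. The rate
$-\dot\sigma=\frac12\mu^{2\nu-2-\delta/2}$ is much larger than $b^{\nu-1}$. So
\eqref{e2} and \eqref{e3} give
\[
 \frac{\dd}{\dd t}\cE_{\sigma(t)}(u(t))
 \leq\sigma^{-1}\bigl(c\dot\sigma+Cb^{\nu-1}\bigr)\norm{u^\sharp}_{\sigma,1/2}^2
 +C\vartheta^2\leq C\vartheta^2 .
\]
Using \eqref{e1} at times $0$ and $t$, and then the choice of $J$, we obtain
\[
 \norm{u^\sharp(t)}_{\sigma(t),0}^2\leq C\vartheta^2(1+T)\leq\tfrac14\mu^{2K+6}.
\]
This closes the continuity argument.

\textbf{Step 4.} We return to $r=\log(1+v)$. Estimate \eqref{main-sob} follows
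from \eqref{sob}, \eqref{moser} and $\norm u_2\leq C\mu^2$. Since
$|v|_\sigma\leq Cb$, applying \eqref{n3} to the series of the logarithm gives
\begin{equation}\label{final}
 \norm{(r,p)}_{\sigma_*/2,0}\leq C\norm u_{\sigma(t),0}
 \leq C\norm u_2+C\norm{u^\sharp}_{\sigma(t),0}\leq C\mu^2 .
\end{equation}
As $\sigma_*\geq\mu^{-1+\delta}$, this implies \eqref{main-exp}.

If $V=V_T$, take $\sigma(t)\equiv\sigma_*$. Then $\norm L$, $\cH_J$ and
$\cE_{\sigma_*}$ are exactly conserved. Step 3 gives
$\norm{u^\sharp}_{\sigma_*,0}\leq C\vartheta$, and no restriction on the time is
needed.
\end{proof}

\subsection{Chains of arbitrary length}

\begin{proof}[Proof of Theorem \ref{thm-fpu}]
Let $K=2\nu+1$ and $N'=\lfloor\mu^{-K}\rfloor$. By Proposition \ref{prop-poly}
we may assume $N>N'$. We compare the solution $U=(r,p)$, near each site, with a
solution of period $N'$.

\textbf{Step 1.} For $n_0\in\Z$ put
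\[
 \varphi(x)=\frac1{\sqrt\pi}\int_{|s|\leq\mu N'/4}e^{-(x-\mu n_0-s)^2}\dd s,\qquad
 F^{n_0}(x)=\sum_{j\in\Z}(\varphi F)(x+j\mu N').
\]
Then $F^{n_0}$ has period $\mu N'$ and is bounded by $eM$ on
$|\operatorname{Im}x|<1/M$. Let $U^{n_0}$ be the solution of period $N'$ with
this profile. Proposition \ref{prop-poly} applies to it, uniformly in $n_0$.

Regard $U$ and $U^{n_0}$ as sequences on $\Z$, and set
\[
 Z(t)=\sup_ne^{-|n-n_0|}|U_n(t)-U^{n_0}_n(t)|.
\]
For $|n-n_0|\leq N'/5$ the data differ by $O(e^{-(\mu N'/20)^2})$, so
$Z(0)\leq e^{-N'/5}$. As long as $\norm U_\infty\leq3b$, the nearest-neighbour
form of \eqref{fpu} gives $Z(t)\leq e^{Ct}Z(0)$. Since $T=o(N')$, it follows
that $Z(t)\leq e^{-N'/6}$. Taking $n=n_0$ and varying $n_0$, we get
$\norm U_\infty\leq2b$. Hence $U$ exists on $[0,T]$, and
\begin{equation}\label{compare}
 |U_n(t)-U_n^{n_0}(t)|\leq e^{-N'/20}\qquad
 \text{for }|n-n_0|\leq N'/10,\quad0\leq t\leq T .
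\end{equation}

\textbf{Step 2.} By Plancherel's identity and the truncation of $\cosh$ used in
Proposition \ref{prop-energy}, the left sides of \eqref{main-sob} and
\eqref{main-exp} are at most $C\av{e(U)}$, where
\[
 e_n(U)=\mu^{-2m}|D^mU_n|^2+\sum_{0\leq j\leq5\sigma_*}c_j(\sigma_*/2)|D^jU_n|^2 .
\]
This density is nonnegative, involves $O(\sigma_*)$ neighbouring sites, and has
coefficients of total size at most $e^{C/\mu}$. By \eqref{main-sob} and
\eqref{final} for $U^{n_0}$, the average of $e_n(U^{n_0})$ over its period is at
most $C\mu^4$. With a larger constant, the same holds for its average over
$|n-n_0|\leq N'/20$. By \eqref{compare} we may replace $U^{n_0}$ by $U$ in the
latter average. Averaging over $n_0\in\Z/N\Z$ gives $\av{e(U)}\leq C\mu^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-toda}]
The Toda flow is global and conserves $\norm L$ and every $\cH_j$. By
\eqref{init} and Proposition \ref{prop-coercive}, for all $N$ and all $t$,
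\[
 \norm{u(t)}_2^2\leq C\mu^4,\qquad\norm{D^mu(t)}_2^2\leq C\mu^{2m+4}.
\]
Since $u=(V_T'(r),p)$, this is \eqref{main-toda}. The statement for
$N\leq\mu^{-K}$ is contained in Proposition \ref{prop-poly}.
\end{proof}

\begingroup\small
\begin{thebibliography}{99}

\bibitem{BCMM} D. Bambusi, A. Carati, A. Maiocchi and A. Maspero, Some analytic
results on the FPU paradox, in \emph{Hamiltonian Partial Differential Equations
and Applications}, Fields Inst. Commun. 75, 2015, 235--254.

\bibitem{BM} D. Bambusi and A. Maspero, Birkhoff coordinates for the Toda
lattice in the limit of infinitely many particles with an application to FPU,
\emph{J. Funct. Anal.} 270 (2016), 1818--1887.

\bibitem{BP} D. Bambusi and A. Ponno, On metastability in FPU, \emph{Comm. Math.
Phys.} 264 (2006), 539--561.

\bibitem{BCP} G. Benettin, H. Christodoulidi and A. Ponno, The
Fermi--Pasta--Ulam problem and its underlying integrable dynamics, \emph{J.
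Stat. Phys.} 152 (2013), 195--212.

\bibitem{BeP} G. Benettin and A. Ponno, Time-scales to equipartition in the
Fermi--Pasta--Ulam problem: finite-size effects and thermodynamic limit,
\emph{J. Stat. Phys.} 144 (2011), 793--812.

\bibitem{BGG} L. Berchialla, L. Galgani and A. Giorgilli, Localization of energy
in FPU chains, \emph{Discrete Contin. Dyn. Syst.} 11 (2004), 855--866.

\bibitem{FFM} W. E. Ferguson, H. Flaschka and D. W. McLaughlin, Nonlinear normal
modes for the Toda chain, \emph{J. Comput. Phys.} 45 (1982), 157--209.

\bibitem{FPU} E. Fermi, J. Pasta and S. Ulam, \emph{Studies of nonlinear
problems}, Los Alamos report LA-1940, 1955.

\bibitem{Fl} H. Flaschka, The Toda lattice. II. Existence of integrals,
\emph{Phys. Rev. B} 9 (1974), 1924--1925.

\bibitem{Fu} F. Fucito, F. Marchesoni, E. Marinari, G. Parisi, L. Peliti, S.
Ruffo and A. Vulpiani, Approach to equilibrium in a chain of nonlinear
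oscillators, \emph{J. Physique} 43 (1982), 707--713.

\bibitem{GPR} M. Gallone, A. Ponno and B. Rink, Korteweg--de Vries and
Fermi--Pasta--Ulam--Tsingou: asymptotic integrability of quasi unidirectional
waves, \emph{J. Phys. A} 54 (2021), 305701.

\bibitem{Gl} G. Glaeser, Racine carr\'ee d'une fonction diff\'erentiable,
\emph{Ann. Inst. Fourier} 13 (1963), 203--210.

\bibitem{GMMP} T. Grava, A. Maspero, G. Mazzuca and A. Ponno, Adiabatic
invariants for the FPUT and Toda chain in the thermodynamic limit, \emph{Comm.
Math. Phys.} 380 (2020), 811--851.

\bibitem{KM} T. Kato and K. Masuda, Nonlinear evolution equations and
analyticity. I, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3 (1986),
455--467.

\bibitem{KS} R. Killip and B. Simon, Sum rules for Jacobi matrices and their
applications to spectral theory, \emph{Ann. of Math.} 158 (2003), 253--321.

\bibitem{MBC} A. Maiocchi, D. Bambusi and A. Carati, An averaging theorem for
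FPU in the thermodynamic limit, \emph{J. Stat. Phys.} 155 (2014), 300--322.

\bibitem{NPVY} F. Nazarov, F. Peherstorfer, A. Volberg and P. Yuditskii, On
generalized sum rules for Jacobi matrices, \emph{Int. Math. Res. Not.} (2005),
155--186.

\bibitem{SW} G. Schneider and C. E. Wayne, Counter-propagating waves on fluid
surfaces and the continuum limit of the Fermi--Pasta--Ulam model, in
\emph{International Conference on Differential Equations (Berlin, 1999)}, World
Scientific, 2000, 390--404.

\bibitem{Sh} D. L. Shepelyansky, Low-energy chaos in the Fermi--Pasta--Ulam
problem, \emph{Nonlinearity} 10 (1997), 1331--1338.

\bibitem{Sj} J. Sj\"ostrand, An algebra of pseudodifferential operators,
\emph{Math. Res. Lett.} 1 (1994), 185--192.

\bibitem{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable
Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{WZ} M. Wang and J. Zeng, A uniform positive lower bound for the
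analyticity radius of KdV on the real line, arXiv preprint, November 2026.

\end{thebibliography}
\endgroup
\end{document}
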